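\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\title[Synchronization by Maxwell's rule]{Spatial integrate-and-fire networks synchronize by Maxwell's rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Noisy integrate-and-fire neurons with instantaneous all-to-all excitation are described, for large populations, by the physical solutions of a singular McKean--Vlasov equation. We place the same neurons on a large torus of dimension $d\ge2$ and couple them within distance $R$. We prove that, as $R\to\infty$, chaos propagates through all synchronization events, but that the limit obeys a different jump rule. The proportion of neurons that fire together is a global minimizer of a potential, and no longer its first local minimizer. We show that the equation with this equal-area rule has exactly one solution, for any coupling $\alpha\in(0,1)$ and any Lipschitz drift that is uniformly positive or zero. Our condition on the size of the torus is optimal. For leaky neurons with small noise, we prove that synchronization recurs for ever, and we compute its limiting period.
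\end{abstract}

\maketitle

\section{Introduction}

A large network of excitatory neurons is often modelled by the nonlinear equation
\begin{equation}\label{eq}
X_t=\xi+\int_0^tb(X_s)\,ds+\alpha e(t)+W_t-M_t,\qquad e(t)=\E M_t .
\end{equation}
Here $X$ is the potential of a typical neuron, $W$ is a Brownian motion and $\alpha\in(0,1)$. The process $M$ counts the spikes, which occur when $X$ reaches $1$. Solutions may remain smooth \cite{DIRT1} or blow up \cite{CCP}. A jump of $e$ is a synchronization event, and the equation does not determine its size. Delarue, Inglis, Rubenthaler and Tanr\'e \cite{DIRT2} introduced \emph{physical} solutions, whose jumps are as small as possible. They proved that all limit points of the fully connected network are physical, and they drew attention to the long time behavior of synchronization events.

Neuronal networks are not fully connected. Using \eqref{eq} for them presumes that only the large number of inputs per neuron matters. For regular interactions this is true: on bounded time intervals, homogeneous networks with diverging degree share one mean-field limit (see \cite{DGL,OR,JZ}). To our knowledge, no such result is available for \eqref{eq} through a synchronization event.

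The aim of this paper is to show that the presumption fails for networks embedded in space, and to find the equation that replaces it. We consider neurons on a large torus, coupled within distance $R\to\infty$. They become independent and follow \eqref{eq}, but the jumps of $e$ obey Maxwell's equal-area rule (Theorem \ref{thm:conv}). The equation with this rule has a unique global solution (Theorem \ref{thm:wp}). The difference is macroscopic. A population at a common potential fires as soon as it is within $\alpha/2$ of the threshold, whereas the fully connected network must reach the threshold. For affine drifts, the spatial network leaves the physical solution strictly before the first jump of the latter (Proposition \ref{prop:diff}). We also describe the long time behavior for leaky neurons with small noise (Theorem \ref{thm:long}).

The mechanism is nucleation. Before it jumps, the physical solution is metastable: a small volley of spikes dies out, but a large one would sustain itself. On a large torus, rare fluctuations produce such a volley somewhere, and it sweeps through the network at once.

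Two difficulties have to be overcome. The dynamics is not monotone, since a region that fires too early may later block a front. Moreover, the jump rule is discontinuous, and $e$ has no a priori regularity. We enclose the network between a shrinking sequence of upper and lower envelopes. A percolation argument shows that the envelopes hold on a giant connected set of neurons. An energy identity, which is conserved precisely by equal-area jumps, forces the envelopes to merge. This gives existence, uniqueness and convergence together.

Section \ref{se:eq} defines the two jump rules and discusses earlier work. Section \ref{se:approx} introduces the network and two discrete-time schemes. The results are stated in Section \ref{se:res} and proved in Section \ref{se:proofs}.

\section{The nonlinear equation: two jump rules}\label{se:eq}

\subsection{Physical solutions and Maxwell solutions}
We write $\fl x_+=\max(\fl x,0)$ and $\Delta f(t)=f(t)-f(t-)$, with the conventions $e(0-)=M_{0-}=0$ and $X_{0-}=\xi$. As in \cite{DIRT2}, spikes are counted by
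\begin{equation}\label{count}
M_t=\sup_{s\le t}\fl{X_s+M_s}_+ .
\end{equation}
Thus $X_t<1$, and $X_t\ge0$ just after a spike. A jump of $e$ of size $\eta$ at time $t$ produces $\fl{X_{t-}+\alpha\eta}_+$ spikes. Its size is therefore a critical point of the potential
\begin{equation}\label{pot}
U_t(\eta)=\int_0^\eta\bigl(a-\E\fl{X_{t-}+\alpha a}_+\bigr)da
=\frac{\eta^2}2-\frac1\alpha\E\sum_{n\ge1}(X_{t-}+\alpha\eta-n)_+ .
\end{equation}
The physical rule of \cite{DIRT2} is
\begin{equation}\label{phys}
\Delta e(t)=\inf\{\eta\ge0:\P(X_{t-}+\alpha\eta\ge1)<\eta\}.
\end{equation}
It stops the jump as soon as $U_t$ starts to increase. The following rule ignores the barriers of $U_t$.

\begin{defin}
A \emph{Maxwell solution} is an adapted c\`adl\`ag pair $(X,M)$, with each $M_t$ integrable, that satisfies \eqref{eq} and \eqref{count}, and such that for every $t\ge0$ the jump $\Delta e(t)$ minimizes $U_t$ over $[0,\infty)$.
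\end{defin}

\subsection{Standing assumptions and related literature}

\begin{assumption}\label{as1}
The drift $b:(-\infty,1]\to\R$ is Lipschitz with constant $\kappa$, and either $\inf b>0$ or $b\equiv0$. The initial potential $\xi$ is independent of $W$, has finite moments of all orders, and satisfies $\xi<1$ a.s.
\end{assumption}

This covers the perfect integrate-and-fire neuron and the leaky neuron with suprathreshold drive. We set $b(x)=b(1)$ for $x>1$.

Without reset and drift, \eqref{eq} is the supercooled Stefan problem. Its physical solutions are studied in \cite{HLS,DNS,CRS,Mu}. They are also selected by a vanishing kinetic undercooling \cite{BS}, just as those of \eqref{eq} are selected by a vanishing delay \cite{DIRT2}. Networks with finitely many types are treated in \cite{NS}, Erd\H os--R\'enyi connections are discussed in \cite{G+}, and local limits on sparse graphs are obtained in \cite{GY}. We do not use or prove the uniqueness of physical solutions.

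The static form of Maxwell's rule is well known. It governs equilibrium in the Kac limit \cite{LP}, although the corresponding dynamics remains of mean-field type on bounded time intervals \cite{DOPT}. The closest results to ours are the threshold saturation theorems of coding theory \cite{KRU,HMU,YJNP}; see \cite{Ka} for several dimensions. They show that a monotone, spatially coupled recursion with a prescribed seed selects the global minimizer of a potential. Lemma \ref{lem:profile} is a version of that principle, and we claim no novelty for it. Here the seeds are spontaneous, and the dynamics is random, non-monotone and runs in continuous time.

We borrow several other ideas. Growth from a rare droplet is classical in bootstrap percolation \cite{AL}. The description of solutions by global stability and an energy balance, and their construction by successive minimizations, come from rate-independent systems \cite{MR}. First moment identities and trapping arguments for this class of equations appear in \cite{HLS}. Nucleation was proposed as a regularization of the Stefan problem in \cite{FPHO}. The return map in Section \ref{se:long} is of the type used in \cite{MS}.

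\section{Two approximations}\label{se:approx}

Let $u$ be non-decreasing and c\`adl\`ag, possibly random, with $u(0-)=0$. A \emph{neuron with input $u$} is a solution of \eqref{eq} and \eqref{count} with $u$ in place of $e$. Its \emph{free part} is $Y_t=\xi+W_t+\int_0^tb(X_s)ds$, so that $M_t=\sup_{s\le t}\fl{Y_s+\alpha u(s)}_+$. Put $W^*_t=\sup_{s\le t}|W_s|$. Since $b\ge0$ and $X\ge0$ after each spike, we have $X_t\ge-|\xi|-2W_t^*$. Hence
\begin{equation}\label{apriori}
\begin{gathered}
0\le b(X_t)\le\bar\beta_t:=b(0)+\kappa(1+|\xi|+2W^*_t),\\
M_t\le\chi_t+\alpha u(t),\qquad\chi_t:=1+W_t^*+t\bar\beta_t .
\end{gathered}
\end{equation}

\subsection{The spatial network}
Distances on $\Z^d$ and on tori are taken in the sup norm.

\begin{assumption}\label{as2}
We have $d\ge2$. For each integer $R\ge1$, $J_R$ is an even probability on $\Z^d$ supported in $\{|i|\le R\}$. Moreover $\sup_RR^d\max J_R<\infty$, and $\sum_i|J_R(i+v)-J_R(i)|\to0$ for each $v\in\Z^d$. The side of the torus is $L=\ell R$, where $\ell=\ell_R$ is an integer.
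\end{assumption}

The uniform distribution on $\{|i|\le R\}$ is an example. Put $K_{ij}=J_R(i-j)$, and let $(\xi^i,W^i)$, $i\in(\Z/L\Z)^d$, be independent copies of $(\xi,W)$. The network is
\begin{equation}\label{net}
X^i_t=\xi^i+\int_0^tb(X^i_s)ds+\alpha u_i(t)+W^i_t-M^i_t,\qquad u_i=\sum_jK_{ij}M^j .
\end{equation}
Simultaneous spikes are resolved by the cascade of \cite{DIRT2}. The neurons at potential $1$ fire first. Then those that these kicks bring to $1$ or above fire, and so on until no new neuron is reached. As $\alpha<1$, a neuron fires at most once in a cascade. By \eqref{apriori},
\begin{equation}\label{resolvent}
u(t)\le\sum_{n\ge0}\alpha^nK^{n+1}\chi_t ,
\end{equation}
so spikes do not accumulate and the network is defined for all time.

Neuron $i$ is a neuron with input $u_i$, and we denote its free part by $Y^i$. The cascade has the following \emph{causality} property. The spikes can be listed chronologically so that, if neuron $j$ emits its $n$th spike at time $s$, then
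\begin{equation}\label{causal}
n\le Y^j_s+\alpha\sum_lK_{jl}\,\#\{\text{spikes of $l$ listed earlier}\}.
\end{equation}
Note that the finite network uses the physical rule. No minimization is built into it.

\subsection{Discrete-time schemes}\label{se:schemes}
A \emph{driver} is a process $Y_t=\xi+W_t+\int_0^t\beta_sds$, where $\beta$ is progressively measurable and $0\le\beta\le\bar\beta$. Given a driver and a deterministic non-decreasing c\`adl\`ag function $f$ with $f(0-)=0$, put
\[
Z=Y+\alpha f,\qquad M_t=\sup_{s\le t}\fl{Z_s}_+,\qquad X=Z-M,\qquad\tau_n=\inf\{t:M_t\ge n\},
\]
and define $U_t$ by \eqref{pot}. We say that $f$ is \emph{Maxwell for $Y$} if, for all $t$, $f(t)=\E M_t$ and $\Delta f(t)$ minimizes $U_t$. A Maxwell solution is the case $\beta=b(X)$.

Fix a mesh $\theta>0$ and let $t_k=k\theta$. Given random variables $y_k$, start from $m_0=a_0=0$ and define
\[
G_k(a)=\E\bigl[m_{k-1}\vee\fl{y_k+\alpha a}\bigr],\qquad V_k(a)=\int_0^a(a'-G_k(a'))\,da'.
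\]
Let $a_k$ be a minimizer of $V_k$ on $\R$, and put $m_k=m_{k-1}\vee\fl{y_k+\alpha a_k}$.
\begin{itemize}
\item The \emph{lower scheme} for $Y$ uses $y_k=Y_{t_k}-\theta$ and the smallest minimizer.
\item The \emph{upper scheme} uses $y_k=\sup_{[t_{k-1},t_k]}Y+\theta$ and the largest minimizer.
\end{itemize}
The function $G_k$ is non-decreasing, right-continuous, non-negative and at most $C+\alpha a_+$. So minimizers exist, and they satisfy $G_k(a-)\ge a\ge G_k(a)$. Hence $a_k=\E m_k\ge a_{k-1}$. Also $m_k\le\chi_{t_k}+\theta+\alpha a_k$, which bounds $a_k$ and all moments of $m_k$, uniformly for $t_k$ bounded and $\theta\le1$.

\section{Results}\label{se:res}

Assumptions \ref{as1} and \ref{as2} are in force.

\subsection{Existence and uniqueness}
\begin{thm}\label{thm:wp}
There is a pathwise unique Maxwell solution on $[0,\infty)$, and it is adapted to the filtration of $(\xi,W)$. For every $t>0$ we have $U_t\ge0$, $\Delta M_t\le1$ a.s., and
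\begin{equation}\label{area}
\int_0^{\Delta e(t)}\bigl(\P(X_{t-}+\alpha\eta\ge1)-\eta\bigr)d\eta=0 .
\end{equation}
Equivalently to \eqref{area}, $\E[1-X_{t-};\Delta M_t=1]=\frac\alpha2\Delta e(t)^2$.
\end{thm}

\subsection{Convergence of the network and propagation of chaos}
Let $(\bar X^i,\bar M^i)$ be the Maxwell solution driven by $(\xi^i,W^i)$. These processes are independent.

\begin{thm}\label{thm:conv}
Assume that $(\log L)/R^d\to\infty$ as $R\to\infty$. Then, at every continuity point $t>0$ of $e$,
\[
\lim_{R\to\infty}\max_i\E\Bigl[|u_i(t)-e(t)|+|M^i_t-\bar M^i_t|+|X^i_t-\bar X^i_t|\Bigr]=0 .
\]
In particular, any fixed number of distinct neurons converge, at such times, to independent Maxwell solutions, and $L^{-d}\sum_iM^i_t\to e(t)$ in $L^1$.
\end{thm}

There is no upper bound on $L$, so the theorem includes the thermodynamic limit $L\to\infty$ followed by $R\to\infty$. The next result shows that the limit differs from the physical one, and that the condition on $L$ cannot be weakened.

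\begin{prop}\label{prop:diff}
\emph{(i)} Let $b$ be affine, and let $\tilde e$ be the mean spike count of a physical solution. If $\tilde e$ jumps at a time $t>0$, then $\tilde e$ and $e$ do not agree on $[0,t)$.

\emph{(ii)} Let $\xi=x_0\in(1-\alpha/2,1)$. Then $e(0)\ge1$. If $(\log L)/R^d$ stays bounded, there is $t>0$ such that $\P(\max_iu_i(t)\le1/2)\to1$.
\end{prop}

\subsection{Long time behavior}
Replacing $W$ by $\sigma W$ amounts to changing time and replacing $b$ by $b/\sigma^2$. The results above therefore hold for every noise level $\sigma>0$.

\begin{thm}\label{thm:long}
Let $b(x)=\mu-x$ with $\mu>1$, let $\xi=\alpha/2$, and put
\[
T=\log\frac{\mu-\alpha/2}{\mu-1+\alpha/2}.
\]
For every $\varepsilon>0$ and all sufficiently small $\sigma$, there are times $0=s_0<s_1<\cdots$ such that the Maxwell solution satisfies, for all $n\ge0$,
\[
|s_{n+1}-s_n-T|\le\varepsilon,\qquad\Delta e(s_{n+1})\ge1-\varepsilon .
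\]
\end{thm}

The population thus cycles between the potentials $\alpha/2$ and $1-\alpha/2$. By comparison, the synchronous cycle of the noiseless fully connected network runs from $\alpha$ to $1$, and has the longer period $\log\frac{\mu-\alpha}{\mu-1}$.

Theorem \ref{thm:long} concerns the limit equation; we prove no estimate uniform in time for the finite network. The case $d=1$, and drifts that change sign, are not covered by our arguments.

\section{Proofs}\label{se:proofs}

\subsection{Stability and energy}
Call a random variable $X\le1$ \emph{stable} if
\[
\E\sum_{n\ge1}(X+\alpha\eta-n)_+\le\frac\alpha2\eta^2\qquad\text{for all }\eta\ge0 .
\]
Thus $X_{t-}$ is stable if and only if $U_t\ge0$. Stability is preserved by dominated convergence.

\begin{lem}\label{lem:static}
Let $X$ be stable, and let $N\ge0$ be an integer random variable with mean $\delta$. Put $\cD=\E\sum_{n=1}^N(n-X)-\frac\alpha2\delta^2$. Then
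\[
\cD\ge\E\bigl[(1-\alpha\delta-X)_+;N\ge1\bigr]\qquad\text{and}\qquad\cD\ge(1-\alpha)\P(N\ge2).
\]
\end{lem}

\begin{proof}
The first bound follows by taking expectations in
\[
\sum_{n=1}^N(n-X-\alpha\delta)\ge(1-X-\alpha\delta)_+\one_{\{N\ge1\}}-\sum_{n\ge1}(X+\alpha\delta-n)_+ .
\]
Put $q_n=\P(N\ge n)$. The first bound, applied to $\one_{\{N\ge n\}}$, gives $\E[1-X;N\ge n]\ge\alpha q_n^2/2$. Since $\delta^2\le\sum_nq_n^2+2\sum_n(n-1)q_n$, we get $\cD\ge(1-\alpha)\sum_n(n-1)q_n$.
\end{proof}

In the setting of Section \ref{se:schemes}, define the energy
\[
\cE_t=\E\sum_{n=1}^{M_t}(n-Y_{\tau_n})-\frac\alpha2f(t)^2 .
\]

\begin{lem}\label{lem:energy}
Suppose that $f(t)=\E M_t$ for all $t$. Then $f$ is Maxwell for $Y$ if and only if, for all $t\ge0$, $X_t$ is stable and $\cE_t\le\alpha\min U_0$. In that case $\cE_t=\alpha\min U_0$. Moreover, for $t>0$, we have $U_t\ge0$, $U_t(\Delta f(t))=0$ and $\Delta M_t\le1$ a.s.
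\end{lem}

\begin{proof}
If $f$ does not jump at $\tau_n$, then $n-Y_{\tau_n}=\alpha f(\tau_n)$. The mean of the measure $dM$ is $df$, so these spikes contribute $\alpha\int_0^tf\,df^c$ to the expectation, where $f^c$ is the continuous part of $f$. At a jump time $s$, with $\eta=\Delta f(s)$, we have $\Delta M_s=\fl{X_{s-}+\alpha\eta}_+$. By \eqref{pot},
\begin{equation}\label{jumpcost}
\E\sum_{n=1}^{\Delta M_s}(n-X_{s-})=\alpha\eta^2-\E\sum_{n\ge1}(X_{s-}+\alpha\eta-n)_+=\frac\alpha2\eta^2+\alpha U_s(\eta).
\end{equation}
The spikes at time $s$ contribute this amount plus $\alpha f(s-)\eta$. Summing gives
\begin{equation}\label{balance}
\cE_t=\alpha\sum_{s\le t}U_s(\Delta f(s)).
\end{equation}
We also have, for $\eta\ge0$,
\[
U_t(\Delta f(t)+\eta)-U_t(\Delta f(t))=\frac{\eta^2}2-\frac1\alpha\E\sum_{n\ge1}(X_t+\alpha\eta-n)_+ .
\]
So $X_t$ is stable when $f$ is Maxwell. If every $X_t$ is stable, then so is $X_{t-}$ for $t>0$, that is, $\min U_t=U_t(0)=0$. The equivalence and the equalities now follow from \eqref{balance}. Finally, $\Delta M_t\le1$ by \eqref{jumpcost} and Lemma \ref{lem:static}.
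\end{proof}

\subsection{Convergence and ordering of the schemes}
We first recall the crossing argument of \cite{DIRT2}.

\begin{lem}\label{lem:cross}
Let $y^n$ be processes that converge a.s., locally uniformly, to a driver $Y$. Let $g_n$ be non-decreasing functions that converge to $f$ at its continuity points in $(0,\infty)$. Then a.s., for every integer $j\ge1$, the first time at which $y^n+\alpha g_n\ge j$ converges to $\tau_j$.
\end{lem}

\begin{proof}
At each continuity point $t>0$ of $f$, the running supremum of $y^n+\alpha g_n$ converges to $S_t=\sup_{s\le t}Z_s$. We have $S_t<j$ for $t<\tau_j$. For $t>\tau_j$ we have $Z_t\ge j+W_t-W_{\tau_j}$, so $S_t>j$ a.s.\ by the strong Markov property.
\end{proof}

\begin{lem}\label{lem:limit}
Let $Y^n$ be drivers that converge a.s., locally uniformly, to a driver $Y$, and let $\theta_n\to0$. For the lower schemes, or for the upper schemes, of $Y^n$ with mesh $\theta_n$, put $f_n=a_k$ on $[t_k,t_{k+1})$. Then a subsequence of $(f_n)$ converges to a function that is Maxwell for $Y$, at its continuity points in $(0,\infty)$. In particular, every driver has a Maxwell function.
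\end{lem}

\begin{proof}
Helly's theorem gives a non-decreasing c\`adl\`ag limit $f$. By Lemma \ref{lem:cross}, the spike times of the schemes converge a.s.\ to the $\tau_j$. Hence $f(t)=\E M_t$ outside a countable set, and then for all $t$ by right-continuity.

Minimality of $a_k$ shows that $y_k+\alpha a_k-m_k$ is stable. So $X_t$ is stable for a dense set of $t$, and hence for all $t$. Next, up to an additive constant, $\alpha V_k$ equals
\[
\Phi_k(a)=\frac\alpha2a^2-\alpha a\,a_{k-1}-\E\sum_{j>m_{k-1}}(y_k+\alpha a-j)_+ .
\]
Using $a_k=\E m_k$, we find
\[
\E\sum_{m_{k-1}<j\le m_k}(j-y_k)-\frac\alpha2a_k^2=\Phi_k(a_k)\le\Phi_k(a_{k-1})\le-\frac\alpha2a_{k-1}^2 .
\]
Thus the discrete energy $\sum_{l\le k}\E\sum_{m_{l-1}<j\le m_l}(j-y_l)-\frac\alpha2a_k^2$ is non-increasing in $k\ge1$. It is therefore at most $\min\Phi_1$. For each $\eta\ge0$, $\Phi_1(\eta)\to\alpha U_0(\eta)$ as $n\to\infty$. In the limit, $\cE_t\le\alpha\min U_0$ for a dense set of $t$, and for all $t$ by \eqref{balance}. Lemma \ref{lem:energy} concludes.
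\end{proof}

\begin{lem}\label{lem:order}
Let $Y^-\le Y\le Y^+$ be drivers, and let $f$ be Maxwell for $Y$. For any mesh, the lower scheme of $Y^-$ and the upper scheme of $Y^+$ satisfy $a_k^-\le f(t_k)\le a_k^+$ for all $k\ge1$.
\end{lem}

\begin{proof}
We prove this by induction, together with $m^-_k\le M_{t_k}\le m_k^+$, which follows from it at each step. Put $G^f_s(a)=\E[M_{s-}\vee\fl{Y_s+\alpha a}]$. By definition, $f(s)$ minimizes a primitive of $a-G^f_s(a)$ over $[f(s-),\infty)$.

We have $G_k^-\le G^f_{t_k}$. Hence $V^-_k(a)\ge V_k^-(f(t_k))$ for $a\ge f(t_k)$, and the smallest minimizer $a_k^-$ is at most $f(t_k)$.

Suppose that $f(t_k)>a_k^+$. For $s\in[t_{k-1},t_k]$ and $a\ge f(s-)$, we have $G^f_s(a)\le G_k^+(a)$. If $a\in(a_k^+,f(t_k)]$ is a value $f(s)$, then $a=G_s^f(a)\le G_k^+(a)$. The rest of this interval is a disjoint union of intervals $[f(s-),f(s))\cap(a_k^+,\infty)$. Over each of them, the integral of $a-G^f_s(a)$ is non-positive by minimality. Therefore $V_k^+(f(t_k))\le V_k^+(a_k^+)$. This is impossible, because $a_k^+$ is the largest minimizer.
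\end{proof}

\subsection{Envelopes and proof of Theorem \ref{thm:wp}}\label{se:env}
We define drivers $Y_n^\pm$, with drifts $\beta_n^\pm$, and deterministic functions $g_n^\pm$. Start from $\beta_0^-=0$, $\beta_0^+=\bar\beta$, $g_0^-=0$ and $g_0^+=\infty$. Given stage $n$, let $a_k^-$ be the lower scheme of $Y_n^-$ and $a_k^+$ the upper scheme of $Y_n^+$, with mesh $\theta=2^{-n}$. On $[t_k,t_{k+1})$, set
\begin{equation}\label{gdef}
g_{n+1}^-=g_n^-\vee(a_k^--\theta),\qquad g_{n+1}^+=g_n^+\wedge(a_{k+1}^++\theta).
\end{equation}
Then put
\begin{gather*}
Z^\pm_{n+1}=Y_n^\pm+\alpha g^\pm_{n+1},\qquad M_{n+1}^\pm(t)=\sup_{s\le t}\fl{Z_{n+1}^\pm(s)}_+,\\
I_{n+1}=[Z^-_{n+1}-M^+_{n+1},\,Z^+_{n+1}-M^-_{n+1}],\\
\beta_{n+1}^-=\bar\beta\wedge\min_{I_{n+1}}b,\qquad\beta_{n+1}^+=\bar\beta\wedge\max_{I_{n+1}}b .
\end{gather*}
By induction, the intervals $[g_n^-,g_n^+]$, $I_n$ and $[\beta_n^-,\beta_n^+]$ are non-empty and decrease with $n$. For $[g_{n+1}^-,g_{n+1}^+]$, non-emptiness holds because it contains any Maxwell function of $Y_n^-$, by Lemma \ref{lem:order}.

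The construction has the following pathwise property, for any neuron with input $u$ and any $n\ge1$:
\begin{equation}\label{trap}
g_n^-\le u\le g_n^+\text{ on }[0,t]\quad\Longrightarrow\quad Y_n^-\le Y\le Y_n^+,\ \ M_n^-\le M\le M_n^+\text{ on }[0,t].
\end{equation}
Indeed, $Y_0^-\le Y\le Y_0^+$ by \eqref{apriori}. If $Y_l^-\le Y\le Y_l^+$ for some $l<n$, then $M_{l+1}^-\le M\le M_{l+1}^+$. So $X\in I_{l+1}$, and $\beta^-_{l+1}\le b(X)\le\beta_{l+1}^+$.

Let $\beta^\pm$ and $Y^\pm$ be the monotone limits of $\beta_n^\pm$ and $Y_n^\pm$. By Lemma \ref{lem:limit}, subsequences of the lower and upper schemes converge to Maxwell functions $f^-$ of $Y^-$ and $f^+$ of $Y^+$. By Lemma \ref{lem:order}, both lie between $g_n^-$ and $g_n^+$. It follows from \eqref{gdef} that $g_n^\pm\to f^\pm$ at continuity points, and that $f^-\le f^+$.

Let $Z^\pm,M^\pm,X^\pm$ be the processes associated with $(Y^\pm,f^\pm)$, and put
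\[
N=M^+-M^-\ge0,\qquad\delta=f^+-f^-=\E N .
\]
By Lemma \ref{lem:cross}, for a.e.\ $(t,\omega)$ the interval $I_n$ tends to $I=[Z^--M^+,Z^+-M^-]$. Therefore
\begin{equation}\label{betas}
\beta^-=\bar\beta\wedge\min_Ib\ge\inf b,\qquad\beta^+=\bar\beta\wedge\max_Ib .
\end{equation}
The length of $I$ is $Y^+-Y^-+\alpha\delta+N$, so Gronwall's lemma gives
\begin{equation}\label{gron}
0\le Y_t^+-Y_t^-\le\kappa e^{\kappa t}\int_0^t(\alpha\delta(s)+N_s)\,ds .
\end{equation}

\begin{prop}\label{prop:rigid}
We have $f^+=f^-$.
\end{prop}

\begin{proof}
\emph{Step 1: relative energy.} For both signs,
\[
\sum_{n\le M_t^\pm}(n-Y^-_{\tau_n^\pm})=\sum_{n\le M_t^\pm}(n-Y_t^-)+\int_0^tM_s^\pm\,dY_s^- .
\]
By Lemma \ref{lem:energy}, the energies of $f^+$ and $f^-$ are both equal to $\alpha\min U_0$. Subtract them, and use $Y_t^-=X_t^--\alpha f^-(t)+M_t^-$. This yields
\begin{equation}\label{rel}
\cD_t+\E\int_0^tN_s\beta_s^-\,ds=\E\int_{[0,t]}(Y_s^+-Y_s^-)\,dM_s^+,
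\end{equation}
where $\cD_t=\E\sum_{n=1}^{N_t}(n-X_t^-)-\frac\alpha2\delta(t)^2$. Since $X_t^-$ is stable, Lemma \ref{lem:static} applies to $\cD_t$. In particular, $\cD_t\ge0$.

\emph{Step 2: the case $b\equiv0$.} Here $Y^+=Y^-$, so $\cD_t=0$ for all $t$. By Lemma \ref{lem:static}, $X_t^-\ge1-\alpha\delta(t)$ a.s.\ on $\{N_t\ge1\}$. Suppose that $\delta(s)>0$. For some $\gamma>0$, the event $\{N_s\ge1,X_s^-<1-\gamma\}$ has positive probability. Choose $t>s$ with $\alpha(f^-(t)-f^-(s))<\gamma/2$. With positive probability, independently of the past, $W-W_s$ stays below $\gamma/2$ on $[s,t]$ and ends below $-\alpha\delta(t)$. On the intersection of these events, $M^-$ is constant on $[s,t]$, so $N_t\ge1$, while $X_t^-<1-\alpha\delta(t)$. This is a contradiction.

\emph{Step 3: the case $\inf b>0$.} Suppose that $t_*=\sup\{t:\int_0^t\delta=0\}$ is finite. Then $N=0$ on $[0,t_*)$, and $Y^+=Y^-$ on $[0,t_*]$ by \eqref{gron}. So $\cD_{t_*}=0$, and Lemma \ref{lem:static} gives $\delta(t_*)\le1$.

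Fix $\rho\in(\alpha,1)$, put $C=\kappa e^{\kappa(t_*+1)}$, and let $t=t_*+\epsilon$ with $\epsilon$ small. By right-continuity, $\alpha\delta\le(\alpha+\rho)/2$ on $[t_*,t]$. As long as $Y^+-Y^-\le(\rho-\alpha)/2$, we have $Z^+-Z^-\le\rho$, hence $N\le1$, and hence $Y^+-Y^-\le2C\epsilon$ by \eqref{gron}. By continuity, these bounds hold throughout $[t_*,t]$ if $\epsilon$ is small. They have two consequences on this interval. First, $X_s^+\le\rho$ whenever $N_s=1$. Second, by \eqref{betas}, $\beta^+\le\bar b:=\max_{[-1,1]}b$ whenever $X^+\ge0$.

Put $\eta=f^+(t)-f^+(t_*)$, and take $\epsilon$ so small that $\alpha\eta\le\rho$ and $\alpha\eta+\bar b\epsilon\le(1-\rho)/2$. Starting from a potential at most $\rho$, the process $X^+$ can spike before time $t$ only if $W$ has an increment of at least $(1-\rho)/2$ during the passage from $\rho$ to $1$. After that spike, $X^+\le\alpha\eta\le\rho$ again. Let $p=\P(2W^*_\epsilon\ge(1-\rho)/2)$. The strong Markov property gives
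\[
\E\bigl[N_s(M_t^+-M_s^+)\bigr]\le\frac p{1-p}\,\delta(s),\qquad s\in[t_*,t].
\]
We insert \eqref{gron} in \eqref{rel} and use Fubini's theorem:
\[
(\inf b)\int_{t_*}^t\delta\le C\int_{t_*}^t\E\bigl[(\alpha\delta(s)+N_s)(M_t^+-M_s^+)\bigr]ds\le C\Bigl(\alpha\eta+\frac p{1-p}\Bigr)\int_{t_*}^t\delta .
\]
Both $\eta$ and $p$ tend to $0$ with $\epsilon$, and the integral is positive. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
By Proposition \ref{prop:rigid} and \eqref{gron}, the two limits coincide. Call them $(Y,X,M,e)$. Then $I=\{X\}$ and $\beta^\pm=\bar\beta\wedge b(X)$. As the drift is non-negative, $X_t\ge-|\xi|-2W_t^*$, so this minimum is $b(X)$. We have constructed a Maxwell solution adapted to $(\xi,W)$.

Consider any Maxwell solution, with mean spike count $e'$ and free part $Y'$. If $g_n^-\le e'\le g_n^+$, then $Y_n^-\le Y'\le Y_n^+$, by \eqref{trap} or, for $n=0$, by \eqref{apriori}. Lemma \ref{lem:order} then gives $g_{n+1}^-\le e'\le g_{n+1}^+$. Letting $n\to\infty$, we obtain $e'=e$ and $Y'=Y$. The remaining assertions follow from Lemma \ref{lem:energy} and \eqref{jumpcost}.
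\end{proof}

\subsection{Typical sites}
We now turn to the network. Limits are taken as $R\to\infty$, and $\ell\to\infty$. Divide the torus into cubic blocks of side $R$, indexed by $z\in(\Z/\ell\Z)^d$. The \emph{data} of neuron $j$ up to time $t$ are $\xi^j$ and $(W^j_s)_{s\le t}$. There is a constant $C_0$ such that, for $v\ge0$, $(Kv)_i$ is at most $C_0$ times the largest average of $v$ over the $3^d$ blocks around $i$.

A \emph{$t$-screen} is, for each $R$, a family of integers $\varrho_z\ge0$, obtained by applying one measurable function to the data of each block up to time $t$, such that
\[
\E\lambda^{\varrho_z}\to1\qquad\text{for every }\lambda>1 .
\]
The $\varrho_z$ are i.i.d. A block is \emph{covered} if it lies within distance $\varrho_z$ of some $z$ with $\varrho_z\ge1$. Let $\cC(\varrho)$ be the nearest-neighbor component of uncovered blocks that contains more than half of all blocks. It is empty if there is no such component.

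A property of sites holds \emph{$t$-typically} if there is a $t$-screen $\varrho$ such that, with probability tending to $1$, the property holds at every site of $\cC(\varrho)$. The dependence on $t$ will matter, because we shall use the noise after time $t$ to create seeds.

\begin{lem}\label{lem:typ}
\emph{(i)} For every screen, a given block belongs to $\cC(\varrho)$ with probability tending to $1$.

\emph{(ii)} A finite conjunction of $t$-typical properties is $t$-typical. If a property is $t$-typical and $r$ is a fixed integer, then $t$-typically it holds at all sites within distance $rR$.

\emph{(iii)} There is $A_0=A_0(t)$ such that $t$-typically $u_i(t)\le A_0$.

\emph{(iv)} Let $H_j^y$ be a function of $j-y$, of $R$ and of the data of $j$ up to time $t$, uniformly bounded in each $L^p$. Fix $r$ and $\gamma>0$. Then $t$-typically in $y$,
\[
|(KH^y)_i-(K\E H^y)_i|\le\gamma\qquad\text{for all }|i-y|\le rR .
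\]
\end{lem}

\begin{proof}
(i) It suffices to show that any two blocks $x,x'$ are joined by uncovered blocks with probability tending to $1$, uniformly in $x,x'$. Changing one coordinate at a time, we may assume that they lie in a common two-dimensional square of side $\ell$.

Suppose that they are not joined within this square. By planar duality, there is a $*$-connected set $\Gamma$ of covered blocks that contains one of them or separates them in the square. Let $n$ be its diameter in the square. If $n<\ell-1$, the complement of its bounding rectangle is connected. In every case, then, all of $\Gamma$ is within distance $n$ of $x$ or of $x'$.

Two points of $\Gamma$ are at distance at least $\fl{n/2}$ on the torus. They are linked by a chain of covering balls with distinct centers $z_1,\dots,z_k$ and radii $r_j=\varrho_{z_j}\ge1$. Thus $|z_{j+1}-z_j|\le r_j+r_{j+1}+1$ and $n\le6\sum r_j$. In particular, $z_1$ is within $7\sum r_j$ of $x$ or $x'$. For given radii, there are at most $\lambda^{\sum r_j}$ such sequences of centers, with $\lambda=\lambda(d)$. The probability of failure is therefore at most
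\[
\sum_{k\ge1}\bigl(\E[\lambda^{\varrho_0};\varrho_0\ge1]\bigr)^k\to0 .
\]

(ii) Sums and integer multiples of screens are screens, and $\cC(\varrho)$ decreases with $\varrho$. The $r$-neighborhood of $\cC((r+1)\varrho)$ is connected and is not covered by $\varrho$. It is therefore contained in $\cC(\varrho)$.

(iii) Let $\bar\chi_z$ be the average of $\chi^j_t$ over block $z$, and put
\[
\varrho_z=\min\{n\ge0:\bar\chi_z\le(1+\E\chi_t)\alpha^{-n/2}\}.
\]
Then $\P(\varrho_z>n)\le\alpha^{np/2}\E|\bar\chi_z-\E\chi_t|^p$ for every $p$, so $\varrho$ is a $t$-screen. If the block of $i$ is uncovered, all blocks within distance $n+1$ of it have $\varrho_z\le n$. So $(K^{n+1}\chi_t)_i\le C_0(1+\E\chi_t)\alpha^{-n/2}$, and \eqref{resolvent} concludes.

(iv) Put $\varrho_z=1$ if $|\sum_{j\in z}K_{ij}(H_j^y-\E H_j^y)|>3^{-d}\gamma$ for some $i,y$ with $|i-y|\le rR$, and $\varrho_z=0$ otherwise. Only $O(R^{2d})$ pairs $(i,y)$ give a non-zero sum. Each sum has $L^p$ norm $O(R^{-d/2})$, by the Marcinkiewicz--Zygmund inequality. Taking $p>4$ shows that $\varrho$ is a $t$-screen. Now apply (ii).
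\end{proof}

\subsection{A spatial profile}
In the next lemma, $K$ acts on $\Z^d$, and $Q=\{|i|\le rR\}$.

\begin{lem}\label{lem:profile}
Let $h:\R\to\R$ be bounded, continuous and non-decreasing. Let $\underline a$ and $\overline a$ be the smallest and largest minimizers of $V(a)=a^2/2-\int_0^ah$. Fix $w_\infty\in\{\inf h,\sup h\}$ and $\varepsilon>0$. There is an integer $r$ such that, for every $R$, there is $w:\Z^d\to[\inf h,\sup h]$ for which $\varphi=Kw$ satisfies
\[
w=h(\varphi)\text{ on }Q,\qquad w=w_\infty\text{ off }Q,\qquad\min_Q\varphi\le\overline a+\varepsilon,\qquad\max_Q\varphi\ge\underline a-\varepsilon .
\]
\end{lem}

\begin{proof}
Let $P(x)=\sup_a(xa-\int_0^ah)$. This function is convex, lower semicontinuous, and infinite outside $[\inf h,\sup h]$. Among functions equal to $w_\infty$ off $Q$, let $w$ minimize
\[
F(w)=\sum_{j\in Q}\Bigl(P(w_j)-\frac{w_j^2}2\Bigr)+\frac14\sum_{i,j}K_{ij}(w_i-w_j)^2 .
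\]
The first order condition at $j\in Q$ is $\varphi_j\in\partial P(w_j)$, that is, $w_j=h(\varphi_j)$.

We have $P(x)-x^2/2\ge V(x)$, with equality when $x=h(x)$. In particular, equality holds at $\overline a$. Compare $w$ with the function equal to $\overline a$ on $Q$. A fraction $O(1/r)$ of $Q$ lies within distance $R$ of its complement, so
\[
\frac1{|Q|}\sum_{j\in Q}\bigl(V(w_j)-\min V\bigr)=O(1/r)
\]
uniformly in $R$. For large $r$, the average of $w$ over $Q$ is therefore within $\varepsilon/2$ of $[\underline a,\overline a]$. By the symmetry of $K$, the averages of $w$ and $\varphi$ differ by $O(1/r)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}
The theorem will follow from the next statement.

\begin{prop}\label{prop:lattice}
Assume that $(\log L)/R^d\to\infty$. For all $n$ and $t$, $t$-typically $g_n^-\le u_i\le g_n^+$ on $[0,t]$.
\end{prop}

\begin{proof}
The case $n=0$ is trivial. Assume the statement for $n$. Write $Y^{j,\pm}$ for the drivers $Y_n^\pm$ built from the data of neuron $j$. By \eqref{trap} and \eqref{apriori}, for every $t$,
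\begin{equation}\label{hyp}
\text{$t$-typically,}\qquad Y^{j,-}\le Y^j\le Y^{j,+}\text{ on }[0,t].
\end{equation}
Let $\theta=2^{-n}$. We prove by induction on $k\ge1$ that, for every $\varepsilon>0$:
\begin{itemize}
\item[(U)] for each $t\le t_k$, $t$-typically $u_i(t)\le a_k^++\varepsilon$;
\item[(L)] $t_k$-typically $u_i(t_k)\ge a_k^--\varepsilon$.
\end{itemize}
By \eqref{gdef} and the monotonicity of $u_i$ in time, these give the statement for $n+1$.

In each of the two proofs we drop the sign from $a_k$, $m_k$ and $G_k$, and we write $m_k^j$ for the copy of $m_k$ built from the data of $j$. We fix $A>a_k$ such that $G_k(A+1)\le A$, which is possible for all large $A$ since $\alpha<1$. Replacing $G_k$ by $G_k\wedge A$ does not change the relevant extreme minimizer $a_k$. We use Lemma \ref{lem:typ}(ii) freely.

\medskip
\emph{Step 1: proof of \emph{(U)}.} We may assume that $t\in(t_{k-1},t_k]$ and that $A\ge\E\chi_t+\alpha A_0$. Apply \eqref{hyp}, and (U) at the earlier grid times with $\varepsilon=\theta$. The margin $\theta$ in the scheme shows that $t$-typically $M^j_{t_{k-1}}\le m^j_{k-1}$. Put
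\[
H_j(a)=m^j_{k-1}\vee\Bigl\lfloor\sup_{[t_{k-1},t]}Y^{j,+}+\alpha a\Bigr\rfloor,\qquad h(a)=\gamma+\frac1\gamma\int_a^{a+\gamma}(G_k\wedge A),
\]
where $0<\gamma\le1$. Then $\E H_j(a)\le G_k(a)$.

As $\gamma\to0$, the potential of $h$ converges locally uniformly to that of $G_k\wedge A$, and its minimizers stay bounded. We may thus fix $\gamma$ so that $\overline a\le a_k+\varepsilon/2$. Lemma \ref{lem:profile}, with $w_\infty=A+\gamma$, provides $r$, $w$, $\varphi$ and a point $x_0\in Q$ with $\varphi(x_0)\le a_k+\varepsilon$.

For a site $y$, set $H_j^y=H_j(\varphi(j-y))$ if $j\in y+Q$, and $H_j^y=\chi_t^j+\alpha A_0$ otherwise. Since $\varphi\le A+1$, we have $\E H_j^y\le w(j-y)-\gamma$ in both cases. By Lemma \ref{lem:typ}(iv), $t$-typically in $y$,
\begin{equation}\label{barrier}
(KH^y)_j\le\varphi(j-y)\qquad\text{for all }j\in y+Q .
\end{equation}

We claim that, $t$-typically in $y$, $M_t^j\le H_j^y$ for all $j$ within distance $R$ of $y+Q$. Outside $y+Q$, this follows from \eqref{apriori} and Lemma \ref{lem:typ}(iii). If it fails inside, consider the first listed spike that brings the count of some $j\in y+Q$ above $H_j^y$. This spike occurs after $t_{k-1}$, because $H_j^y\ge m^j_{k-1}$. By \eqref{causal} and \eqref{barrier}, the new count is at most $\sup_{[t_{k-1},t]}Y^{j,+}+\alpha\varphi(j-y)$. It is therefore at most $H_j^y$, a contradiction.

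The claim and \eqref{barrier} give $u_{y+x_0}(t)\le a_k+\varepsilon$. This proves (U).

\medskip
\emph{Step 2: a movable profile for \emph{(L)}.} Let $t=t_k$, and put
\[
h(a)=-4\gamma+\frac1\gamma\int_{a-\gamma}^a(G_k\wedge A).
\]
Fix $\gamma>0$ so small that $\underline a\ge a_k-\varepsilon/2$. Lemma \ref{lem:profile}, with $w_\infty=\inf h=a_{k-1}-4\gamma$, provides $r$, $w$, $\varphi\le A$ and a point $x_0\in Q$ with $\varphi(x_0)\ge a_k-\varepsilon$.

For an integer $n_0$ and a time $s\in(t_{k-1},t)$, put
\[
H_j(a)=n_0\wedge\Bigl(m^j_{k-1}\vee\fl{Y_s^{j,-}-\theta/2+\alpha a}\Bigr).
\]
Say that $j$ \emph{falls} if $W_t^j-W_s^j<-\theta/2$. We have $\P(Y^{j,-}_s-\theta/2\ge Y^{j,-}_t-\theta)\to1$ as $s\uparrow t$. So we can choose $n_0$ large, and then $s$ close to $t$, such that
\[
\E H_j(a)\ge G_k(a)-\gamma\quad\text{for all }a\in[-\infty,A],\qquad\P(j\text{ falls})\le\frac\gamma{2C_0n_0}.
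\]
Set $H_j^y=H_j(\varphi(j-y))$ if $j\in y+Q$, and $H_j^y=H_j(-\infty)$ otherwise. Then $\E H_j^y\ge w(j-y)+3\gamma$. These variables depend only on the data up to time $s$.

Apply \eqref{hyp}, (L) at the earlier grid times with $\varepsilon=\theta$, and Lemma \ref{lem:typ}(iv). They give an $s$-screen $\varrho$ such that, with probability tending to $1$, every site $y$ of $\cC(\varrho)$ satisfies:
\begin{itemize}
\item[(a)] $M_s^j\ge m^j_{k-1}$ and $Y_s^j\ge Y_s^{j,-}$, for all $|j-y|\le(r+2)R$;
\item[(b)] $(KH^y)_i\ge\varphi(i-y)+2\gamma$, for all $i$ within distance $1$ of $y+Q$.
\end{itemize}
Since $b\ge0$, (a) implies that $M_t^j\ge H_j(u_j(t))$ whenever $j$ does not fall.

Call a block \emph{calm} if the proportion of its neurons that fall is at most $\gamma/(C_0n_0)$. This has probability tending to $1$. Hence
\[
\varrho'_z=(r+3)\bigl(\varrho_z+\one_{\{z\text{ is not calm}\}}\bigr)
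\]
is a $t$-screen. All blocks within distance $r+2$ of $\cC(\varrho')$ are calm.

Call a site $y$ \emph{ignited} if $M_t^j\ge H_j^y$ for all $j\in y+Q$ that do not fall. Suppose that a site $y$ of $\cC(\varrho')$ is ignited. The falling neurons contribute at most $\gamma$ to $KH^y$. So (a) and (b) give
\begin{equation}\label{ignite}
u_i(t)\ge\varphi(i-y)+\gamma\qquad\text{for all $i$ within distance $1$ of }y+Q .
\end{equation}
By Assumption \ref{as2}, for large $R$ the values of $\varphi=Kw$ at neighboring sites differ by at most $\gamma$. If $y'$ is a neighbor of $y$, we deduce that $u_i(t)\ge\varphi(i-y')$ on $y'+Q$. Thus $y'$ is ignited as well.

Since $\cC(\varrho')$ is connected, one ignited site in it makes all its sites ignited. In that case \eqref{ignite} gives $u_{y+x_0}(t)\ge a_k-\varepsilon$ for every site $y$ of $\cC(\varrho')$, which is (L).

\medskip
\emph{Step 3: existence of a seed.} Call a block $z$ a \emph{seed} if $W_t^j-W_s^j\ge\alpha A$ for all neurons $j$ in the blocks within distance $r$ of $z$. Let $y$ be a site of a seed that belongs to $\cC(\varrho')$. By (a), $M_t^j\ge H_j(A)\ge H_j^y$ on $y+Q$, so $y$ is ignited.

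Condition on all data up to time $s$, and on the set of calm blocks. This determines $\cC(\varrho')$, and the increments in different blocks remain independent. Put $q=\P(W_t-W_s\ge\alpha A)>0$. A block whose increments are all at least $\alpha A$ is calm. So a calm block has this property with conditional probability at least $q^{R^d}$.

If $\cC(\varrho')$ is non-empty, it contains at least $c\ell^d$ blocks with disjoint $r$-neighborhoods, where $c=c(r,d)>0$. The conditional probability that none of them is a seed is at most
\[
\exp\bigl(-c\,\ell^d\,q^{(2r+1)^dR^d}\bigr).
\]
This tends to $0$, because $(\log\ell)/R^d\to\infty$. The proof of (L) is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
By translation invariance, it suffices to consider one site $i$. Fix $n$. By Proposition \ref{prop:lattice} and Lemma \ref{lem:typ}(i), with probability tending to $1$ we have $g_n^-\le u_i\le g_n^+$ on $[0,t]$. On this event, \eqref{trap} encloses $(Y^i,M^i)$ in the envelopes of stage $n$. These also enclose the Maxwell solution with the same data.

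As $n\to\infty$, the gaps between the envelopes at time $t$ tend to $0$ a.s. This follows from Proposition \ref{prop:rigid} and Lemma \ref{lem:cross}, since a continuity point of $e$ is a.s.\ not a spike time. We obtain convergence in probability. The moment bounds from \eqref{apriori} and \eqref{resolvent} turn it into convergence in $L^1$. Finally, $\sum_iM^i=\sum_iu_i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:diff}}
(i) Suppose that $\tilde e=e$ on $[0,t)$. A neuron is determined by its data and its input, so $X_{t-}$ has the same law in both solutions. Hence $U_t\ge0$. By \eqref{phys}, $U_t$ is non-increasing on $[0,\Delta\tilde e(t)]$, so it vanishes there. This means that $X_{t-}$ has density $1/\alpha$ on an interval $(1-\epsilon,1)$.

Write $b(x)=\mu-\lambda x$. For $s<t$, put
\[
\hat X_s=e^{\lambda(s-t)}X_s+\int_{(s,t)}e^{\lambda(v-t)}(\mu\,dv+\alpha\,de(v)).
\]
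Between spikes, $d\hat X_s=e^{\lambda(s-t)}dW_s$, and $\hat X_{t-}=X_{t-}$. For $s$ close to $t$, a spike moves $\hat X$ from a small neighborhood of $1$ to a small neighborhood of $0$. On any compact subinterval of $(0,1)$, the law of $\hat X_s$ therefore solves a time-changed heat equation for $s$ close to $t$. Its mass is at most $1$. By interior estimates, $X_{t-}$ has a real analytic density on $(0,1)$. This density equals $1/\alpha>1$ on all of $(0,1)$, which is absurd.

(ii) We have $U_0(1)=\frac12-(x_0+\alpha-1)/\alpha<0$, so $e(0)>0$. As $e(0)=\fl{x_0+\alpha e(0)}_+$ is an integer, $e(0)\ge1$.

Put $\epsilon=(1-x_0)/2$ and $H_j=\fl{x_0+\epsilon+W_t^{j,*}+t\bar\beta^j_t}_+$. For each $\lambda>0$, $\E e^{\lambda H_j}\to1$ as $t\downarrow0$. Let $c=\sup_RR^d\max J_R$. The inequalities of Chernoff and Jensen give
\[
\P\bigl((KH)_i>\epsilon\bigr)\le\exp\bigl(-c^{-1}R^d(\lambda\epsilon-\log\E e^{\lambda H_0})\bigr).
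\]
If $\log L=O(R^d)$, we choose $\lambda$ large and then $t$ small, so that this is $o(L^{-d})$. With probability tending to $1$, we then have $KH\le\epsilon$ at every site. By \eqref{causal}, no spike up to time $t$ can be the first to violate the bounds $M^j\le H_j$. Hence $u_i(t)\le\epsilon\le1/2$ for all $i$. \qed

\subsection{Proof of Theorem \ref{thm:long}}\label{se:long}
Let $\psi_t(y)=\mu-(\mu-y)e^{-t}$, so that $\psi_T(\alpha/2)=1-\alpha/2$. The drift is at least $\mu-1$, and $X\ge0$ at time $0$ and after each spike. Therefore
\begin{equation}\label{tail}
\P(X_t<-y)\le e^{-2(\mu-1)y/\sigma^2},\qquad y>0,
\end{equation}
and likewise for $X_{t-}$. In particular, all moments of $X_t$ are bounded, uniformly in $t$ and $\sigma\le1$.

\emph{Step 1: one cycle.} Suppose that
\begin{equation}\label{ind}
\sigma+\E|X_{s_n}-\alpha/2|\le r .
\end{equation}
In this step, $o(1)$ refers to $r\to0$ and is uniform in $n$. Let $x$ solve $dx=b(x)dt+\alpha\,de$ with $x_{s_n}=\alpha/2$. Let $s_{n+1}$ be the first time at which $x\ge1-\alpha/4$ or $e-e(s_n)\ge1/4$. The length of the cycle is bounded, since $x_t\ge\psi_{t-s_n}(\alpha/2)$.

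Until the next spike, $X-x$ is an Ornstein--Uhlenbeck process with noise $\sigma$. So a spike occurs in $(s_n,s_{n+1})$ with probability $o(1)$. By the moment bounds and \eqref{apriori},
\[
e(s_{n+1}-)-e(s_n)=o(1),\qquad\E|X_{s_{n+1}-}-\hat x|=o(1),\qquad\text{where }\hat x=\psi_{s_{n+1}-s_n}(\alpha/2).
\]
Stability at $\eta=1$ gives $\hat x\le1-\alpha/2+o(1)$. By the definition of $s_{n+1}$, it follows that $\eta_n:=\Delta e(s_{n+1})\ge1/4-o(1)$. The last identity of Theorem \ref{thm:wp} then gives $1-\hat x=\alpha\eta_n/2+o(1)$. Since $\eta_n\le1$, we conclude that
\begin{equation}\label{regular}
|s_{n+1}-s_n-T|+\bigl(e(s_{n+1}-)-e(s_n)\bigr)+(1-\eta_n)\le\omega(r),
\end{equation}
where $\omega(r)\to0$ as $r\to0$. It remains to show that, for $r$ small and then $\sigma$ small, \eqref{ind} holds for all $n$. It holds for $n=0$. Assume it up to index $n$, so that \eqref{regular} holds for all cycles up to time $s_{n+1}$.

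\emph{Step 2: the return map.} Consider a noiseless neuron that starts at $y\in[0,1)$, evolves freely for time $T$, and then receives a kick $\alpha$. Define $y_1\in(\alpha/2,1)$ by $\psi_T(y_1)=1$. The final potential is
\[
\Theta(y)=\begin{cases}\alpha/2+e^{-T}(y-\alpha/2),&y<y_1,\\[2pt]\alpha+\dfrac{\mu e^{-T}}{\mu-1}(y-y_1)\pmod1,&y\ge y_1 .\end{cases}
\]
This is a homeomorphism of the circle $\R/\Z$, and the second slope exceeds $1$. It has one repelling fixed point $y_*\in(y_1,1)$, and all other orbits converge to $\alpha/2$.

Because $b\ge\mu-1>0$, the threshold is crossed transversally. Consider a cycle satisfying \eqref{regular} during which the increments of $\sigma W$ are small. It maps $y\in[0,1)$ to a point of $[0,1)$ close to $\Theta(y)$ in $\R/\Z$. The error tends to $0$ with $r$ and the size of these increments, uniformly in $y$.

Let $B=[\alpha/4,3\alpha/4]$. There is $c>0$, depending only on $\alpha$ and $\mu$, with the following property for small $r$ and $\sigma$, where $p=e^{-c/\sigma^2}$. A neuron in $B$ at time $s_k$ spikes exactly once in the cycle, at time $s_{k+1}$, and returns to $B$, except with probability $p$. This holds because $\Theta$ maps $B$ into its interior, and the free paths from $B$ stay below $1$ up to time $T$. Since $X_{s_k}<0$ requires $X_{s_k-}<-\alpha/2$, we may also assume by \eqref{tail} that $\P(X_{s_k}<0)\le p$.

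Next we show that there is an integer $n_*$ such that, from any $y\in[0,1)$, a neuron is in $B$ after $n_*$ cycles with probability at least $p^{1/2}$. Fix a small $\gamma>0$. Choose $n_*$ such that $\Theta^{n_*}(y)$ is within $\alpha/8$ of $\alpha/2$ whenever $y$ is at distance at least $\gamma$ from $y_*$. For such $y$, and for $r$ and $\sigma$ small, the required probability is at least $1/2$.

If $|y-y_*|<\gamma$, fix a short time $\epsilon$, independent of $\gamma$, during which free paths starting near $y_*$ stay away from $1$. We ask $\sigma W$ to stay close to a straight line that rises by $3\gamma$ in time $\epsilon$. By the Cameron--Martin formula, this has probability at least $e^{-C\gamma^2/\sigma^2}$ for small $\sigma$, with $C$ independent of $\gamma$. Up to a small error, the neuron then behaves as if it had started between $2\gamma$ and $C\gamma$ to the right of $y_*$, and the previous case applies. It suffices to choose $\gamma$ with $C\gamma^2\le c/3$, and then $n_*$, $r$ and $\sigma$, in this order.

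\emph{Step 3: closing the induction.} Put $q_k=\P(X_{s_k}\notin B)$. Step 2 gives $q_0=0$ and
\[
q_{k+1}\le q_k+p,\qquad q_{k+n_*}\le(1-p^{1/2})q_k+(n_*+1)p .
\]
Hence $q_k\le Cp^{1/2}$ for $k\le n+1$, with $C$ independent of $n$ and $\sigma$.

Let $X'$ be an independent copy of $X$, and put $v_k=\E|X_{s_k}-X'_{s_k}|$. When both copies spike only at $s_{k+1}$, their difference evolves as an Ornstein--Uhlenbeck process. The Cauchy--Schwarz inequality on the complementary event gives
\[
v_{k+1}\le e^{-T/2}v_k+C(\sigma+p^{1/4}).
\]
As $v_0=0$, we get $v_{n+1}\le C(\sigma+p^{1/4})$.

Finally, the equal-area rule gives $\E[X_{s_{n+1}};\Delta M_{s_{n+1}}=1]=\alpha\eta_n^2/2$, and $1-\eta_n\le q_n+p$. So $|\E X_{s_{n+1}}-\alpha/2|\le Cp^{1/4}$, and
\[
\E|X_{s_{n+1}}-\alpha/2|\le v_{n+1}+Cp^{1/4}\le C(\sigma+p^{1/4}).
\]
For small $\sigma$, this gives \eqref{ind} at index $n+1$. Taking $r$ with $\omega(r)\le\varepsilon$ completes the proof. \qed

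\end{document}
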